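\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\title[Kodaira--Spencer algebras]{Higher derived brackets and\\ Kodaira--Spencer algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{de}{Definition}
\theoremstyle{remark}
\newtheorem{ex}{Example}[section]
\newtheorem{rem}{Remark}[section]

\def\co{\colon\thinspace}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\KS}{KS}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cone}{Cone}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
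\newcommand{\PP}{{\mathbb P}}
\newcommand{\Gm}{{\mathbb G}_m}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\pt}{{\mathrm{pt}}}
\newcommand{\s}{\sigma}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Pit}{\widetilde{\Pi}}

\begin{document}

\begin{abstract}
We show that every finite-dimensional positively graded
$L_\infty$-algebra with finitely many brackets and algebraic
structure constants is quasi-isomorphic to the Kodaira--Spencer
algebra of a smooth projective rational variety. More precisely,
every polynomial homological vector field over $\QQ$ on a
finite-dimensional non-negatively graded space defines the base of a
family of such varieties that is universal, in the derived sense, at
each point. This is a derived form of Murphy's law, and it holds with
no extra smooth factor. In particular, every singularity defined over
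$\QQ$ is itself a Kuranishi space. We deduce a complete description
of the Kodaira--Spencer algebras of rational varieties without vector
fields. The proof presents the space of higher derived brackets as a
diagram of homogeneous spaces and makes this diagram rigid by means
of lattices.
\end{abstract}

\maketitle

{\small\noindent\textbf{Keywords:} Homotopy Lie algebra, derived
bracket, homological vector field, Kodaira--Spencer algebra,
Kuranishi space, Murphy's law\par}

\section{Introduction}

The deformations of a compact complex manifold $X$ are governed by
its Kodaira--Spencer algebra, the differential graded Lie algebra of
$(0,*)$-forms with values in the tangent bundle. The Kuranishi space
of $X$ depends only on the quasi-isomorphism class of this
algebra~\cite{GM}, that is, on an $L_\infty$-structure on
$H^*(X,T_X)$. The idea of reading higher obstructions as the brackets
of a homotopy Lie algebra goes back to Schlessinger and Stasheff
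(see~\cite{SS} and the introduction to~\cite{Vo}). It is now a
theorem of Pridham~\cite{Pr} and Lurie~\cite{DAGX} that in
characteristic zero formal moduli problems and homotopy Lie algebras
are equivalent notions. On the algebraic side, Voronov's higher
derived brackets~\cite{Vo} produce homotopy Lie algebras in great
abundance. One would like to know which of them occur in the
deformation problem from which the subject started.

The main known result is Vakil's ``Murphy's law''~\cite{Va}: every
singularity of finite type over $\ZZ$ appears, up to smooth
morphisms, in the deformation space of a smooth projective variety.
It leaves two things open. First, it concerns only the classical zero
locus of the obstruction map $H^1(T_X)\to H^2(T_X)$, and this locus
does not determine the homotopy Lie algebra. Second, it gives no
control of the smooth factor. Even the question of Morrow and Kodaira
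whether a Kuranishi space can be a non-reduced point was answered
only much later, by Bauer and Pignatelli~\cite{BP}.

In this paper we remove both restrictions in characteristic zero. Let
$Q$ be a polynomial homological vector field with rational
coefficients on a finite-dimensional space
$V=V^0\oplus\dots\oplus V^\ell$. At each zero $s$ of $Q$ the higher
derived brackets
\begin{equation}\label{eqbr}
 \{a_1,\ldots,a_n\}_s=[\ldots[[Q,a_1],a_2],\ldots,a_n](s)
\end{equation}
form an $L_\infty$-algebra. We prove that \textit{this algebra is
quasi-isomorphic to the whole Kodaira--Spencer algebra of a smooth
projective rational variety}, up to the usual shift of degrees.
Conversely, the Kodaira--Spencer algebra of any smooth projective
variety with $H^0(T_X)=0$ and $H^{>0}(\OO_X)=0$ has this form. So for
such varieties the description is complete.

There are two ingredients. The first comes from the interpretation of
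$V$ in~\cite[\S5]{Vo} as the homotopy fiber of an inclusion of
differential Lie algebras $K\to L$. We turn this homotopy fiber into
a finite diagram of ordinary homogeneous spaces of unipotent groups.
After compactifying these spaces and adding to the diagram the action
of lattices and of one dilation, we get a diagram of projective
varieties whose deformation complex vanishes in all degrees. The
second ingredient is a construction by products and blow-ups which
replaces a finite diagram of rational varieties by a single variety
with the same derived deformations.

In Section~\ref{secsetup} we fix the setting and list the facts from
deformation theory that we use. In Section~\ref{secmain} we state the
main theorem and prove it with the help of a theorem on diagrams.
Section~\ref{secappl} contains examples and the converse statement.
The theorem on diagrams is proved in Section~\ref{secdiag}, which
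depends only on Section~\ref{secsetup}. Related work and remaining
questions are discussed in Section~\ref{secdiscuss}.

\medskip
\textit{Terminology and notation.} Gradings are cohomological, and
$k$ is a field of characteristic zero. Limits and fibers of spaces,
complexes and derived schemes are taken in the homotopy sense. A
smooth projective variety $X$ over $k$ is \textit{acyclic} if
$\RG(X,\OO_X)=k$. Rational varieties are acyclic, and acyclicity is
preserved by products and by blow-ups with smooth centers. We often
omit pull-backs from the notation for vector bundles.

\section{Setup and preliminaries}\label{secsetup}

Let $V=V^0\oplus\dots\oplus V^\ell$ be a finite-dimensional graded
vector space over $\QQ$. We regard it as a graded manifold, so the
linear coordinates on $V^j$ have degree $-j$.

\begin{de}
A \textit{polynomial $Q$-manifold} is a derived affine scheme
$S=\Spec(\QQ[V],Q)$, where $Q$ is a polynomial vector field of degree
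$1$ on $V$ with $Q^2=0$.
\end{de}

A point $s\in S(k)$ is an element of $V^0\otimes k$ with $Q(s)=0$.
Evaluation at $s$ projects the vector fields onto the Abelian
subalgebra of constant fields. By~\cite[Theorem~1 and
Example~4.1]{Vo}, the brackets~\eqref{eqbr} satisfy all the higher
Jacobi identities. They are symmetric and have degree $1$. We denote
by $\mathfrak l_s$ the corresponding $L_\infty$-algebra in the
antisymmetric convention. Its underlying space is $(V\otimes k)[-1]$,
which lies in degrees $1,\ldots,\ell+1$. Every finite-dimensional
positively graded $L_\infty$-algebra over $\QQ$ with finitely many
non-zero brackets is obtained in this way, with $s=0$.

\begin{rem}\label{remnumber}
Let $A$ be a smooth $\QQ$-algebra presented as a complete
intersection, and let $R$ be obtained from $A$ by freely adjoining
finitely many generators of negative degrees, with some differential.
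Then $\Spec R$ is equivalent to a polynomial $Q$-manifold. Indeed,
the Koszul complex maps to $A$ by a surjective quasi-isomorphism, and
the differentials of the new generators can be lifted one after
another. In particular $A$ may be a number field. Thus algebraic
coefficients are no more general than rational ones.
\end{rem}

We use formal moduli problems in the sense of~\cite{DAGX}. These are
certain functors $F$ from local Artinian dg $k$-algebras,
concentrated in degrees $\leq0$, to spaces. Each has a tangent
complex. Passing to the tangent complex preserves limits, and a map
is an equivalence if and only if it is a quasi-isomorphism on tangent
complexes~\cite[\S1.2]{DAGX}. Hence a map with trivial fiber is an
equivalence. Likewise, a map of fiber sequences which is an
equivalence on bases and on fibers is an equivalence.

By~\cite{Pr,DAGX}, equivalent formal moduli problems correspond to
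quasi-isomorphic $L_\infty$-algebras. The formal neighborhood
$\widehat S_s$ corresponds to $\mathfrak l_s$. The deformation
problem $\Def(X)$ of a smooth variety corresponds to its
\textit{Kodaira--Spencer algebra} $\KS(X)=\RG(X,T_X)$,
see~\cite{Hi,DAGX}.

More generally, let $D$ be a diagram of smooth $k$-schemes indexed by
a small $\infty$-category $\cC$. We define $\Def(D)(A)$ as the space
of $\cC$-diagrams of smooth derived $A$-schemes together with an
identification of their reduction with $D$. This is a formal moduli
problem, and a colimit of indexing categories gives a limit of
deformation problems.

All our computations reduce to two standard formulas
(\cite[Ch.~III]{Il}; see \cite[\S19.4]{SAG} for the derived setting).
Let $Z\to X\to N$ be morphisms, where $Z$ and $X$ are smooth and $N$
is a derived scheme locally of finite presentation. Let $T_{X/N}$ be
the fiber of $T_X\to T_N$. Write $\Map(X,N)$ for the deformations of
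the given map with $X$ and $N$ fixed. Write $\Def(Z/X/N)$ for the
deformations of $X$ and of the two maps, with $Z$, $N$ and the
composite fixed. The tangent complexes are
\begin{align}
 T\Map(X,N)&=\RG(X,T_N),\label{eqmap}\\
 T\Def(Z/X/N)&=\Cone\bigl(\RG(X,T_{X/N})\to\RG(Z,T_{X/N})\bigr),
 \label{eqdef}
\end{align}
naturally in all the data. The second formula says that a deformation
of $X$ over $N$ with base $k\oplus k[n]$ is a section of
$T_{X/N}[n+1]$, and that a lift of $Z\to X$ is a null-homotopy of
this section over $Z$. For $Z=\varnothing$ we write $\Def(X/N)$. If
$X$ is a closed subvariety of a smooth $N$, its tangent complex is
$\RG$ of the normal bundle.

We need two facts about indexing categories. Suppose that $\cC$ is
the union of disjoint full subcategories $\cC'$ and $\cC''$ with no
arrows from $\cC'$ to $\cC''$. To extend a diagram $D'$ from $\cC'$
to $\cC$ is the same as to give a diagram $D''$ on $\cC''$ and a
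natural map
\begin{equation}\label{eqkan}
 D''(c)\longrightarrow\lim_{c\to c',\ c'\in\cC'}D'(c').
\end{equation}
This is the universal property of the right Kan extension.

Next, call an $\infty$-category \textit{finite} if it is
categorically equivalent to a finite simplicial set. Finite
$\infty$-categories are closed under pushouts. For every finite $\cC$
there is a finite poset $I$ and a functor $I\to\cC$ that exhibits
$\cC$ as the localization of $I$ at some set of
arrows~\cite[\S6.3.7]{Ker}. Since a deformation of an isomorphism is
an equivalence, in this situation
\begin{equation}\label{eqloc}
 \Def(D)\simeq\Def(D|_I).
\end{equation}

The following example shows the mechanism of the proof in the
simplest case.

\begin{ex}\label{exbs}
The group $\langle\gamma,\delta\mid\delta\gamma\delta^{-1}
=\gamma^2\rangle$ acts on $\PP^1$ by $\gamma(t)=t+1$ and
$\delta(t)=2t$. Regard this action as a diagram with one object. Its
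tangent complex is, up to a shift, the cochain complex of the group
with coefficients in $\mathfrak{sl}_2$. The spaces
$H^0(\langle\gamma\rangle,\mathfrak{sl}_2)$ and
$H^1(\langle\gamma\rangle,\mathfrak{sl}_2)$ are lines of weights $-1$
and $2$ for the dilations. So $\delta-1$ is invertible on both, and
the tangent complex vanishes in every degree.
\end{ex}

\section{Main theorem}\label{secmain}

\begin{thm}\label{thmmain}
For every polynomial $Q$-manifold $S$ there is a smooth proper
morphism $\cX\to S$ whose fibers are projective rational varieties
and which has the following property. For every field $k\supset\QQ$
and every $s\in S(k)$, the classifying map
\[
 \widehat S_s\longrightarrow\Def(\cX_s)
\]
is an equivalence. In particular, $\KS(\cX_s)$ is quasi-isomorphic to
$\mathfrak l_s$ as an $L_\infty$-algebra.
\end{thm}

We shall first obtain $\widehat S_s$ as the deformation problem of a
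diagram. The passage to a single variety is provided by the next
theorem, which is proved in Section~\ref{secdiag}.

\begin{thm}\label{thmdiag}
Let $I$ be a finite poset and $T$ a derived affine scheme over $\QQ$.
To every $I$-diagram $D$ of smooth proper $T$-schemes with acyclic
projective fibers one can assign a smooth proper $T$-scheme $M(D)$
with acyclic projective fibers, functorially for equivalences and
base change. For $T=\Spec k$ the resulting map
\[
 \Def(D)\longrightarrow\Def(M(D))
\]
is an equivalence, and $M(D)$ is rational if all the $D(i)$ are.
\end{thm}

We begin by making $Q$ homogeneous. Fix an integer $d\geq2$ bounding
the polynomial degrees of the components of $Q$. Give the coordinates
on $V^j$ the \textit{weight} $d^{j+1}$. If $\xi$ is such a
coordinate, then $Q\xi$ involves only coordinates on
$V^0,\ldots,V^{j-1}$, so its monomials have weight at most $d^{j+1}$.
Add a coordinate $t$ of degree $0$ and weight $1$, and multiply each
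monomial by the power of $t$ that brings its weight up to $d^{j+1}$.
We get a polynomial $Q$-manifold $S'=\Spec(\QQ[V'],Q')$, where
$V'=V\oplus\QQ$. The field $Q'$ has weight $0$ and vanishes at the
origin, and $Q't=0$. For any rational $t_0\neq0$, the fiber of
$t\co S'\to\mathbb A^1$ over $t_0$ is isomorphic to $S$ by rescaling
the coordinates.

For a subset $\s\subset\{0,\ldots,\ell\}$, let $\Lambda_\s$ be the
exterior algebra on generators $e_a$, $a\in\s$, of degree $-1$ and
weight $0$, with the differential $\partial e_a=1$. We have
$\Lambda_\varnothing=\QQ$. For $\s\neq\varnothing$ the complex
$\Lambda_\s$ is contractible. The graded manifold
$V'\otimes\Lambda_\s$ of maps from $\Spec\Lambda_\s$ to $V'$ carries
the homological vector field induced by $Q'$ and $\partial$. Its
coordinates of positive degree generate a differential ideal. Setting
them equal to zero gives a polynomial $Q$-manifold $S_\s$ with
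underlying space $(V'\otimes\Lambda_\s)^{\geq0}$. These form a
strictly commutative cube, with $S_\varnothing=S'$.

\begin{lem}\label{lemcube}
\textnormal{(a)} For $\s\neq\varnothing$, the derived scheme $S_\s$
is equivalent to its classical truncation $X_\s$. This is an affine
space with homogeneous coordinates, and its tangent space at the
origin is the space of cocycles $Z^0(V'\otimes\Lambda_\s)$.

\textnormal{(b)} The map $S'\to\lim_{\s\neq\varnothing}X_\s$ is an
equivalence on the formal neighborhood of every point of $S'$.
\end{lem}

\begin{proof}
(a) The linearization of $S_\s$ at the origin is the part in degrees
$\geq0$ of a contractible complex. So its cohomology is
$Z^0=Z^0(V'\otimes\Lambda_\s)$, placed in degree $0$. Choose
homogeneous linear coordinates of degree $0$ on $S_\s$ that restrict
to a basis of $(Z^0)^*$. They are cocycles, because there are no
functions of degree $1$. The inclusion of the polynomial algebra they
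generate into the algebra of functions on $S_\s$ is a
quasi-isomorphism on indecomposables. Therefore it is a
quasi-isomorphism on the graded quotients of the filtration by powers
of the augmentation ideal. This filtration is finite in each weight,
so the inclusion is a quasi-isomorphism.

(b) We have to show that the cube of tangent complexes at a point of
$S'$ is homotopy Cartesian. The complexes are bounded, so it suffices
to check this in each degree. In degree $m\geq0$ the cube is
\[
 \s\longmapsto\bigoplus_{p\leq\ell}
 V'^{\,m+p}\otimes\Lambda_\s^{-p}\otimes k .
\]
It is a direct sum of cubes, each corresponding to a monomial in the
$e_a$ of length $p\leq\ell$. Some index $a\in\{0,\ldots,\ell\}$ is
absent from this monomial. The corresponding summand is constant in
the direction $a$, and hence is homotopy Cartesian.
\end{proof}

Let $L$ be the Lie algebra of polynomial vector fields of negative
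weight on $V'$, with the differential $[Q',\,\cdot\,]$. It is
finite-dimensional and nilpotent, and it contains the constant
fields. Let $P\co L\to V'$ be the evaluation at the origin. Its
kernel $K$ is a differential subalgebra. These are the data
of~\cite[\S5]{Vo}, where $V'$ is identified with the homotopy fiber
of $K\to L$. We need a version of that statement for groups. Let
$G_\s$ be the unipotent group over $\QQ$ with Lie algebra
$Z^0(L\otimes\Lambda_\s)$. The weights define an action of $\Gm$ on
$G_\s$ and on $X_\s$.

\begin{lem}\label{lemhom}
For $\s\neq\varnothing$ the group $G_\s\rtimes\Gm$ acts on $X_\s$,
naturally in $\s$, and $G_\s$ acts transitively.
\end{lem}

\begin{proof}
A point of $X_\s$ with values in an ordinary ring $A$ is a
homomorphism of dg $\Lambda_\s$-algebras
$\QQ[V']\otimes\Lambda_\s\to A\otimes\Lambda_\s$. The Lie algebra
$Z^0(L\otimes\Lambda_\s)$ acts on the source by locally nilpotent
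$\Lambda_\s$-linear derivations commuting with the differential. This
gives the action. Up to sign, the derivative of the orbit map of the
origin is
\[
 P\otimes1\co Z^0(L\otimes\Lambda_\s)\longrightarrow
 Z^0(V'\otimes\Lambda_\s).
\]
It is surjective because $K\otimes\Lambda_\s$ is contractible. So the
orbit is an open $\Gm$-invariant neighborhood of the origin. As the
weights are positive, it is all of $X_\s$.
\end{proof}

Let $J$ be the poset of non-empty subsets $\s$, with a greatest
element $\infty$ added. Let $X_\infty$ be the line with coordinate
$t$, and let $G_\infty=\Ga$ act on it by translations. A vector field
of negative weight takes $t$ to a constant. Hence the maps
$t\co X_\s\to X_\infty$ are equivariant for surjections
$G_\s\to G_\infty$. We obtain a $J$-diagram of homogeneous spaces
$X_j=G_j/H_j$, where $H_j$ is the stabilizer of the origin. We denote
its arrows by $f_{jl}\co X_j\to X_l$.

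Our next task is to compactify this diagram.

\begin{de}
A \textit{weighted space of length $r$} is an affine space
$X=W_0\times\dots\times W_r$, where the vector coordinate $\xi_i$ on
$W_i$ has weight $d^i$. A map from $X$ to a weighted space of length
$r'\leq r$ is \textit{triangular} if its components have the form
\[
 A_i\xi_i+g_i(\xi_0,\ldots,\xi_{i-1}),\qquad 0\leq i\leq r',
\]
where $A_i$ is an injective linear map and the monomials of $g_i$
have weight at most $d^i$.
\end{de}

By Lemma~\ref{lemcube}, each $X_\s$ is a weighted space of length
$\ell+1$, and $t$ is its only coordinate of weight $1$. The space
$X_\infty$ has length $0$. The maps $f_{jl}$ are homogeneous and
triangular, and $G_j\rtimes\Gm$ acts by triangular maps.

\begin{lem}\label{lemcomp}
Every weighted space $X$ has a smooth projective compactification
$\Xb$ with the following properties.

\textnormal{(a)} Triangular maps, and algebraic families of them,
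extend to the compactifications.

\textnormal{(b)} If $f\co X\to X'$ is homogeneous and triangular and
$E=f^*T_{\Xb'}$, then the restriction $\RG(\Xb,E)\to\Gamma(X,E)$ is a
quasi-isomorphism in all weights $\leq0$.
\end{lem}

\begin{proof}
We construct a tower $\Xb=Y_r\to\dots\to Y_0\to Y_{-1}=\pt$ and
invertible sheaves $\LL_i$ of rational functions on $Y_i$, starting
with $\LL_{-1}=\OO$. Let $Y_i$ be the fiberwise projective completion
of the vector bundle $W_i\otimes\LL_{i-1}^{d}$ over $Y_{i-1}$. Let
$D_i$ be its divisor at infinity, and put $\LL_i=\LL_{i-1}^d(D_i)$.
For the projection $\pi\co Y_i\to Y_{i-1}$, the cohomology of
projective space gives
\begin{align}
 \mathrm R\pi_*\LL_i^{a}
 &=\bigoplus_{\alpha\geq0,\ |\alpha|\leq a}
   \xi_i^{\alpha}\,\LL_{i-1}^{d(a-|\alpha|)}
   &&(a\geq0),\label{eqpos}\\
 \mathrm R\pi_*\LL_i^{-a}
 &=\bigoplus_{\alpha\geq1,\ |\alpha|<a}
   \xi_i^{-\alpha}\,\LL_{i-1}^{-d(a-|\alpha|)}[-\dim W_i]
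   &&(a>0).\label{eqneg}
\end{align}
Here $\alpha$ is a multi-index, the inequalities for $\alpha$ apply
to each entry, and the formulas are $\Gm$-equivariant. By induction,
\eqref{eqpos} shows that $\RG(Y_i,\LL_i^a)$ is the space of
polynomials in $\xi_0,\ldots,\xi_i$ of weight at most $ad^i$. In the
same way, \eqref{eqneg} shows that all weights of
$\RG(Y_i,\LL_i^{-a})$ are strictly greater than $-ad^i$.

(a) Suppose that the map has been extended to $Y_{i-1}\to Y'_{i-1}$
so that $D'_m$ pulls back to $D_m$ for $m<i$. Then $g_i$ is a section
of $W'_i\otimes\LL_{i-1}^d$. So $(A_i,g_i)$ is a fiberwise injective
affine map of vector bundles. It extends to the projective
completions, and $D'_i$ pulls back to $D_i$. The argument works over
any base.

(b) Consider the relative Euler sequences
\[
 0\to\OO\to(W'_i\otimes\LL'_i)\oplus\OO(D'_i)
 \to T_{Y'_i/Y'_{i-1}}\to0 .
\]
They are $\Gm$-equivariant when $W'_i$, the space of constant vector
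fields, has weight $-d^i$. It therefore suffices to prove the
assertion with $E$ replaced by $\OO$, by $W'_i\otimes\LL_i$ and by
$\OO(D_i)$.

For $\OO$, both sides consist of the constants in weights $\leq0$.
For $W'_i\otimes\LL_i$, both sides consist of the $W'_i$-valued
polynomials of weight at most $d^i$. Finally,
\[
 \RG(\Xb,\OO(D_i))=\QQ\oplus
 \bigl(W_i^*\otimes\RG(Y_{i-1},\LL_{i-1}^{-d})\bigr).
\]
The weights of the second summand are positive. For $i=0$ they equal
$1$, and for $i>0$ they exceed $d^i-d\cdot d^{i-1}=0$. So in weights
$\leq0$ both sides again consist of the constants.
\end{proof}

By density, the extensions in (a) respect composition. Thus the
$\Xb_j$ form a $J$-diagram of smooth projective rational varieties
with compatible actions of the groups $G_j\rtimes\Gm$.

We now replace these groups by discrete ones. A \textit{lattice} in a
unipotent $\QQ$-group $G$ is a finitely generated Zariski dense
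subgroup of $G(\QQ)$. Let $\varphi$ be the automorphism of $G_j$ that
multiplies the part of weight $-w$ of the Lie algebra by $2^w$. It is
the conjugation by an element $\delta=2^{\pm1}$ of $\Gm(\QQ)$.

For $\s=\{0,\ldots,\ell\}$, choose a homogeneous basis of the Lie
algebra of $G_\s$. After multiplying it by a sufficiently divisible
integer, we may assume that its $\ZZ$-span is closed under the
Campbell--Hausdorff product. This gives a lattice which $\varphi$
maps into itself. Intersect it with the other groups $G_\s$, which
are subgroups of this one, and project it to $G_\infty$. We obtain a
diagram of lattices $\Pi_{j,1}\subset G_j(\QQ)$. The groups
$\Pi_{j,0}=\Pi_{j,1}\cap H_j(\QQ)$ are lattices in $H_j$. All these
lattices are mapped into themselves by $\varphi$. For
$\varepsilon=0,1$ put
\[
 \Pit_{j,\varepsilon}=\langle\,\Pi_{j,\varepsilon},\delta\mid
 \delta\gamma\delta^{-1}=\varphi(\gamma),\
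 \gamma\in\Pi_{j,\varepsilon}\,\rangle .
\]
The group $\Pit_{j,1}$ acts on $\Xb_j$, and $\Pit_{j,0}$ fixes the
origin. The classifying space of $\Pit_{j,\varepsilon}$ is the
mapping torus of a self-covering of a compact nilmanifold, so it has
the homotopy type of a finite complex.

We write $C(\,\cdot\,,\,\cdot\,)$ for the cochain complex of a
discrete or an algebraic group.

\begin{lem}\label{lemcoh}
Let $j\leq l$, let $E=f_{jl}^*T_{\Xb_l}$, and let $E|_0$ be the fiber
of $E$ at the origin. Then the restriction
\[
 C\bigl(\Pit_{j,1},\RG(\Xb_j,E)\bigr)\longrightarrow
 C\bigl(\Pit_{j,0},E|_0\bigr)
\]
is a quasi-isomorphism.
\end{lem}

\begin{proof}
If $\Pi$ is a lattice in a unipotent group $G$ and $W$ is a
finite-dimensional algebraic representation, then
$C(G,W)\to C(\Pi,W)$ is a quasi-isomorphism. This is a form of
Nomizu's theorem~\cite{No}. (Filtering $W$ and using a central series
reduces it to $\ZZ\subset\Ga$ with trivial coefficients.) It extends
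to bounded complexes with finite-dimensional cohomology.

The cochain complex of a mapping torus is the fiber of $\delta-1$. So
the map in the lemma is obtained by taking the fibers of $\delta-1$
on the two sides of
\begin{equation}\label{eqalg}
 C\bigl(G_j,\RG(\Xb_j,E)\bigr)\longrightarrow C(H_j,E|_0).
\end{equation}
These complexes are graded by weight, and $\delta$ acts in weight $w$
as $2^{\pm w}$. It is therefore enough to show that \eqref{eqalg} is
a quasi-isomorphism in weight $0$.

We have $C^p(G_j,W)=\OO(G_j)^{\otimes p}\otimes W$, and the weights
of $\OO(G_j)$ are non-negative. Hence the part of weight $0$ involves
only the weights $\leq0$ of $W$. By Lemma~\ref{lemcomp}(b) we may
replace $\RG(\Xb_j,E)$ by $\Gamma(X_j,E)$. By Lemma~\ref{lemhom} this
is the representation induced from the representation $E|_0$ of
$H_j$. Since $G_j/H_j$ is affine, induction is exact, and the
assertion is Shapiro's lemma~\cite[I.4.6 and I.5.13]{Ja}.
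\end{proof}

Define a category $\cC$ as follows. Its objects are the pairs
$(j,\varepsilon)\in J\times\{0<1\}$. If
$(j,\varepsilon)\leq(l,\varepsilon')$, the arrows from the first pair
to the second are the elements of $\Pit_{l,\varepsilon'}$. There are
no other arrows. To compose two arrows, we map both to the group of
the final object and multiply. Thus $\cC\to J\times\{0<1\}$ is a left
fibration with fibers $B\Pit_{j,\varepsilon}$.

The category $\cC$ is finite as an $\infty$-category. Indeed, it is
built by attaching $F\times\Delta^p$ along $F\times\partial\Delta^p$
once for each chain $c_0<\dots<c_p$ in $J\times\{0<1\}$, where $F$ is
the fiber over $c_0$.

Define a $\cC$-diagram $D$ by $D(j,1)=\Xb_j$ and $D(j,0)=\pt$, where
the point is viewed as the origin of $\Xb_j$. An arrow $\gamma$ acts
as $\gamma\circ f_{jl}$.

\begin{lem}\label{lemrigid}
Over any field $k\supset\QQ$, the formal moduli problem $\Def(D)$ is
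trivial.
\end{lem}

\begin{proof}
For an upward closed subset $U\subset J$, let $D_U$ be the part of
$D$ lying over $U$. Let $j$ be minimal in $U$ and put
$U'=U\setminus\{j\}$. By induction it suffices to prove that the
fiber $F$ of $\Def(D_U)\to\Def(D_{U'})$ is trivial.

We apply~\eqref{eqkan}. For a left fibration, the category of arrows
out of an object is equivalent to the category of arrows out of its
image in the base. Hence the limit in~\eqref{eqkan} is
$N=\lim_{l>j}\Xb_l$ for the object $(j,1)$, and it is
$\lim_{l>j}\pt=\pt$ for the object $(j,0)$. Thus $F$ classifies a
$\Pit_{j,1}$-equivariant deformation of $\Xb_j$ over $N$, together
with a $\Pit_{j,0}$-equivariant lift to it of the given point of $N$.
In other words, $F$ is the following fiber product of homotopy fixed
points:
\[
 \Def(\Xb_j/N)^{h\Pit_{j,1}}
 \times_{\Def(\Xb_j/N)^{h\Pit_{j,0}}}
 \Def(\pt/\Xb_j/N)^{h\Pit_{j,0}} .
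\]
By~\eqref{eqdef}, its tangent complex is the cone of the restriction
\[
 C\bigl(\Pit_{j,1},\RG(\Xb_j,T_{\Xb_j/N})\bigr)\longrightarrow
 C\bigl(\Pit_{j,0},T_{\Xb_j/N}|_0\bigr).
\]
The equivariant complex $T_{\Xb_j/N}$ is the fiber of
$T_{\Xb_j}\to\lim_{l>j}f_{jl}^*T_{\Xb_l}$. So it is obtained by
finite limits from the bundles considered in Lemma~\ref{lemcoh}. That
lemma remains true after extending scalars to $k$, because the
classifying spaces are finite. Hence the cone vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Choose a non-trivial translation $\gamma\in\Pi_{\infty,1}$ and put
$t_0=\gamma(0)$. Identify $S$ with the fiber of $S'$ over $t_0$. Let
$J_1$ be the poset $J$ with one more element $o$, comparable only
with $\infty$ and smaller than it. Define a functor $J_1\to\cC$ as
follows. It sends $j\in J$ to $(j,1)$ and the arrows of $J$ to the
unit elements. It sends $o$ to $(\infty,0)$ and the arrow $o<\infty$
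to $\gamma$. Then
\[
 \lim D|_{J_1}=\Bigl(\lim_{\s\neq\varnothing}\Xb_\s\Bigr)
 \times_{\PP^1}\{t_0\}.
\]
By Lemma~\ref{lemcube}(b), the natural map $S\to\lim D|_{J_1}$ is an
equivalence on formal neighborhoods.

Let $J_1^{\triangleleft}$ be $J_1$ with a least element added, and
form the pushout of $\infty$-categories
\[
 \cC^+=\cC\sqcup_{J_1}J_1^{\triangleleft}.
\]
It is finite. The map $S\to\lim D|_{J_1}$ extends the constant family
$D\times S$ to a $\cC^+$-diagram $D^+$ of smooth proper $S$-schemes,
whose value at the new object is $S$. Its fiber $D_s^+$ consists of
$D$ and one extra point with a cone over $D|_{J_1}$.

The fiber of $\Def(D_s^+)\to\Def(D)$ classifies deformations of this
cone. So it is the formal neighborhood of the image of $s$ in
$\lim D|_{J_1}$. By Lemma~\ref{lemrigid}, the classifying map
$\widehat S_s\to\Def(D_s^+)$ is an equivalence.

Finally, choose a finite poset $I$ and a localization $I\to\cC^+$,
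and put $\cX=M(D^+|_I)$. The classifying map of this family at $s$ is
the composite
\[
 \widehat S_s\to\Def(D_s^+)\to\Def(D_s^+|_I)\to\Def(\cX_s).
\]
The second arrow is an equivalence by~\eqref{eqloc}, and the third is
an equivalence by Theorem~\ref{thmdiag}. The same theorem shows that
$\cX_s$ is projective and rational.
\end{proof}

Together with Remark~\ref{remnumber}, the theorem gives the following
statement.

\begin{cor}\label{corlinf}
Every finite-dimensional $L_\infty$-algebra over $\overline\QQ$ that
lies in positive degrees and has finitely many non-zero brackets is
quasi-isomorphic to the Kodaira--Spencer algebra of a smooth
projective rational variety. In particular, this holds for every
finite-dimensional positively graded dg Lie algebra over
$\overline\QQ$.
\end{cor}

\section{Applications}\label{secappl}

In this section $k=\CC$. We start with a consequence that involves no
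derived geometry.

\begin{cor}\label{corkur}
Let $S_0$ be a scheme of finite type over $\QQ$ and let
$s\in S_0(\CC)$. There is a smooth projective rational variety $X$
whose Kuranishi space is isomorphic to the analytic germ $(S_0,s)$.
Moreover, $H^i(X,T_X)=0$ for $i\neq1,2$.
\end{cor}

\begin{proof}
We may assume that $S_0$ is given by equations $f_1=\dots=f_m=0$ in
an affine space $V^0$. Take $V^1=\QQ^m$ with coordinates $\eta_a$,
and put $Q=\sum f_a\,\partial/\partial\eta_a$. Let $X=\cX_s$. The
restriction of $\cX$ to $S_0$ induces a map from $(S_0,s)$ to the
Kuranishi space of $X$. By Theorem~\ref{thmmain}, applied to ordinary
Artinian algebras, this map is an isomorphism on completed local
rings. Hence it is an isomorphism of germs. The vanishing holds
because $\mathfrak l_s$ lies in degrees $1$ and $2$.
\end{proof}

\begin{ex}\label{exfat}
The spectrum of any Artinian local $\CC$-algebra defined over
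$\overline\QQ$ is a Kuranishi space. If the algebra is not $\CC$, the
variety is rigid but not infinitesimally rigid. For
$Q=x^n\,\partial/\partial\eta$ with $n\geq2$, we obtain a rational
variety with $h^1(T_X)=h^2(T_X)=1$ and Kuranishi space
$\Spec\CC[x]/(x^n)$.
\end{ex}

\begin{ex}
Taking $Q=0$, we see that any finite sequence of non-negative
integers occurs as $h^1(T_X),h^2(T_X),\ldots$ for a rational variety
with homotopy Abelian Kodaira--Spencer algebra. Taking $Q$ quadratic,
we see that any finite-dimensional positively graded Lie algebra
defined over $\overline\QQ$ occurs as $H^*(X,T_X)$, with $\KS(X)$
formal.
\end{ex}

\begin{ex}
Let $x$ and $\eta$ have degrees $-2$ and $-2n-1$, and let
$Q=x^n\,\partial/\partial\eta$ with $n\geq3$. The resulting variety
has $H^i(T_X)=0$ for $i\leq2$, so classical deformation theory
detects nothing at all. Nevertheless $\KS(X)$ is not formal. Its
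cohomology consists of the lines $H^3(T_X)$ and $H^{2n+2}(T_X)$,
which are joined by a non-zero bracket with $n$ arguments.
\end{ex}

The finiteness and arithmetic hypotheses in Theorem~\ref{thmmain} are
necessary, in the following sense.

\begin{thm}\label{thmclass}
For an $L_\infty$-algebra $\mathfrak l$ over $\CC$, the following are
equivalent.
\begin{enumerate}
\item[(a)] $\mathfrak l\simeq\KS(X)$ for a smooth projective
rational variety $X$ with $H^0(X,T_X)=0$.
\item[(b)] $\mathfrak l\simeq\KS(X)$ for an acyclic variety $X$ with
$H^0(X,T_X)=0$.
\item[(c)] $\mathfrak l\simeq\mathfrak l_s$ for a polynomial
$Q$-manifold $S$ and a point $s\in S(\CC)$.
\end{enumerate}
\end{thm}

\begin{proof}
Theorem~\ref{thmmain} shows that (c) implies (a), and (a) implies
(b). Assume (b). Embed $X$ in $\PP^n$ by a complete linear system
with $H^{>0}(X,\OO(1))=0$. The Euler sequence gives
$\RG(X,T_{\PP^n})=\mathfrak{pgl}_{n+1}$. So $\Map(X,\PP^n)$ is the
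formal group of $\mathrm{PGL}_{n+1}$.

Let $\mathbf H$ be the derived Hilbert scheme of smooth subschemes of
$\PP^n$ over $\overline\QQ$ (\cite{CFK}, \cite[\S8.3]{Thesis}). It is
locally of finite presentation, since its truncation is locally of
finite type and its cotangent complex is perfect. By the fiber
sequence $\Map(X,\PP^n)\to\Def(X/\PP^n)\to\Def(X)$, the formal
neighborhood of $X$ in the stack $[\mathbf H/\mathrm{PGL}_{n+1}]$ is
$\Def(X)$. As $H^0(X,T_X)=0$, this stack is Deligne--Mumford near
$X$, and so it has an \'etale chart over $\overline\QQ$.

By~\cite[Theorem~4.1]{BBJ}, such a chart is covered by spectra of
algebras obtained from a smooth $\overline\QQ$-algebra by freely
adjoining finitely many generators of negative degrees. These data
are defined over a number field, and a smooth algebra over a number
field is locally a complete intersection over $\QQ$. Now (c) follows
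from Remark~\ref{remnumber}.
\end{proof}

\begin{ex}
For $\lambda\neq0,1$, consider the quotient of $\CC[x,y]$ by the
quartic $xy(x-y)(x-\lambda y)$ and all monomials of degree $5$. Its
spectrum is the Kuranishi space of a rational variety without vector
fields if and only if $\lambda$ is algebraic. One direction is
Example~\ref{exfat}. For the other, use Theorem~\ref{thmclass}. The
local ring of an isolated complex point of a scheme of finite type
over $\QQ$ is defined over $\overline\QQ$, so the $j$-invariant of
the quartic is algebraic.
\end{ex}

\section{Case of diagrams of varieties}\label{secdiag}

Here we prove Theorem~\ref{thmdiag}. We use blow-ups over a derived
base as defined by Khan and Rydh~\cite[\S4]{KR}, and only for closed
embeddings $C\to A$ of smooth schemes over that base. The blow-up
$\Bl_CA$ is proper over $A$ and smooth over the base. It commutes
with base change, and over a field it is the usual blow-up.

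We also use their universal property in the following form. Let $E$
be a relative Cartier divisor in a smooth scheme $Y$ over the base.
Suppose that we have a commutative square formed by $E\to Y$,
$C\to A$ and maps $E\to C$, $Y\to A$. If it is Cartesian on classical
truncations and induces a surjection of conormal bundles, then it
determines a lift $Y\to\Bl_CA$.

\begin{lem}\label{lemstab}
The following maps are equivalences, for smooth projective schemes
over $k$.

\textnormal{(a)} The product map
$\Def(X)\times\Def(Y)\to\Def(X\times Y)$, if $X$ and $Y$ are acyclic.

\textnormal{(b)} The forgetful map $\Def(q\co M\to N)\to\Def(M)$, if
$\mathrm Rq_*\OO_M=\OO_N$.

\textnormal{(c)} The blow-up map $\Def(C\to A)\to\Def(\Bl_CA)$, if
$C\to A$ is a closed embedding and the normal bundle has no
cohomology on the components of $C$ of codimension one.
\end{lem}

\begin{proof}
Part (a) is the K\"unneth formula. In (b) the fiber is
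$\Def(M/N/\pt)$, which is trivial by~\eqref{eqdef} and the projection
formula.

For (c), let $\pi\co\tilde A\to A$ be the blow-up. By (b) we may
replace $\Def(\tilde A)$ by $\Def(\pi)$. Taking fibers over
$\Def(A)$, we have to compare $\Def(C/A)$ with $\Def(\tilde A/A)$.
The map between them is defined for every open subset of $A$,
compatibly with restriction. So its tangent map comes from a map of
complexes of sheaves on $A$,
\[
 \nu\longrightarrow\mathrm R\pi_*T_{\tilde A/A}[1],
\]
where $\nu$ is the normal bundle of $C$.

The complex $T_{\tilde A/A}[1]$ is the sheaf $\pi^*T_A/T_{\tilde A}$.
It is the universal quotient bundle of $\nu$ on the exceptional
divisor~\cite[Lemma~15.4]{Fu}. Its direct image is $\nu$ on the
components of codimension at least two, and zero on the others. The
latter components contribute nothing, by assumption. On the former we
have a map of sheaves $\nu\to\nu$. Blowing up is equivariant under
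local infinitesimal automorphisms of $A$, so this map commutes with
the projection $T_A\to\nu$. Hence it is the identity.
\end{proof}

Let $\Sigma$ be the blow-up of $\PP^2$ at four rational points in
general position, and let $E_0$ and $E_1$ be two of its exceptional
curves. They are disjoint, and for $a=0,1$ we have
\begin{equation}\label{eqsigma}
 \RG(\Sigma,T_\Sigma)=0,\quad \RG(\Sigma,\OO(-E_a))=0,\quad
 \RG(E_a,\OO_{E_a}(E_a))=0 .
\end{equation}
The first equality holds because $\mathfrak{sl}_3$ maps
isomorphically to the sum of the tangent spaces at the four points.
The other two hold because $\Sigma$ is acyclic and $E_a$ is a
projective line with normal bundle $\OO(-1)$.

\begin{proof}[Proof of Theorem~\ref{thmdiag}]
Write $X_i=D(i)$, and take all products over $T$. Put
\[
 B_i=\prod_{j\geq i}\Sigma,\qquad B_{>i}=\prod_{j>i}\Sigma .
\]
The $B_i$ form an $I$-diagram under the projections. We shall
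construct an $I$-diagram $Y$ and a natural transformation
$\iota_i\co X_i\times B_i\to Y_i$. For an upward closed subset
$U\subset I$ we write $M_U=\lim_{j\in U}Y_j$. The following two
conditions will hold.
\begin{enumerate}
\item[(i)] The map $Y_i\to M_{\{j>i\}}$ is smooth and proper, with
acyclic projective fibers.
\item[(ii)] The map $\iota_i$ is a closed embedding. For
$T=\Spec k$, the derived direct image of its normal bundle to $X_i$
is zero.
\end{enumerate}
If $i$ is minimal in $U$, then
\begin{equation}\label{eqmu}
 M_U=M_{U\setminus\{i\}}\times_{M_{\{j>i\}}}Y_i .
\end{equation}
So (i) implies that the $M_U$ are smooth and proper over $T$. It also
implies that the projections between them are smooth and proper, and
that the derived direct image of the structure sheaf under such a
projection is the structure sheaf.

\smallskip
\textit{The construction.} Suppose that $Y$ and $\iota$ have been
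defined on all $j>i$. Put
\[
 N=M_{\{j>i\}},\qquad Z=X_i\times B_{>i}.
\]
The maps $Z\to X_j\times B_j\to Y_j$ give a map $m\co Z\to N$.
Together with the projection to $X_i$ it gives a map
$Z\to X_i\times N$. This is a closed embedding, because the $\iota_j$
are. In $W=X_i\times N\times N$ consider the smooth subschemes
\[
 W_0=Z\times N,\qquad W_1=X_i\times\Delta_N ,
\]
where $\Delta_N$ is the diagonal. They meet transversally in a copy
of $Z$. Each of them is smooth over the last factor $N$. Define
\[
 Y_i=\Bl_{(W_0\times E_0)\sqcup(W_1\times E_1)}(W\times\Sigma),
\]
and map it to $N$ through the last factor of $W$. The centers are
disjoint and smooth over $N$, so (i) holds.

The subscheme $Z\times\Sigma$ of $W\times\Sigma$ meets the centers in
the divisors $Z\times E_0$ and $Z\times E_1$. By the universal
property it lifts to a closed embedding
$\iota_i\co X_i\times B_i=Z\times\Sigma\to Y_i$. The composite of
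this embedding with $Y_i\to N$ is given by $m$. By~\eqref{eqkan},
this extends both $Y$ and $\iota$ to the element $i$.

To check (ii), let $\nu_a$ be the restriction to $Z$ of the normal
bundle of $W_a$ in $W$. Let $y_a$ be a system of local equations of
$W_a$, and let $u_a$ be a local equation of $E_a$. The image of
$\iota_i$ is cut out by $y_0/u_0$ and $y_1/u_1$. Thus its normal
bundle is
\[
 \bigl(\nu_0\boxtimes\OO(-E_0)\bigr)\oplus
 \bigl(\nu_1\boxtimes\OO(-E_1)\bigr).
\]
By~\eqref{eqsigma}, its direct image vanishes already on $Z$.

We put $M(D)=M_I$. Every step is functorial for equivalences and
commutes with base change.

\smallskip
\textit{Comparison of the deformations.} Now let $T=\Spec k$. We
prove by induction on $U$ that $\Def(D|_U)\to\Def(M_U)$ is an
equivalence. The case $U=\varnothing$ is trivial. Let $i$ be minimal
in $U$, and put $U'=U\setminus\{i\}$ and $M=M_{U'}$. Keep the
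notation $N$, $Z$ introduced above, and let $q\co M\to N$ be the
projection.

By~\eqref{eqmu}, the variety $M_U$ is the blow-up of
$A=X_i\times N\times M\times\Sigma$ along the disjoint union $C$ of
\[
 C_0=Z\times M\times E_0\quad\text{and}\quad
 C_1=X_i\times(\text{graph of }q)\times E_1 .
\]
In particular, $M_U$ is projective and acyclic, and it is rational if
the $X_j$ are.

Let $F$ be the formal moduli problem of deforming the variety $X_i$,
the morphism $q\co M\to N$ and the subscheme $Z\subset X_i\times N$
simultaneously. The formulas for $A$ and $C$ make sense for any such
deformation. So our map factors as
\[
 \Def(D|_U)\xrightarrow{\ \alpha\ }F\xrightarrow{\ \beta\ }
 \Def(C\to A)\longrightarrow\Def(M_U).
\]
If $C_a$ has codimension one, it is the whole preimage of $E_a$, and
its normal bundle has no cohomology by~\eqref{eqsigma}. So the last
arrow is an equivalence by Lemma~\ref{lemstab}(c).

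The map $\beta$ covers the product map
\[
 \Def(X_i)\times\Def(N)\times\Def(M)\longrightarrow\Def(A),
\]
which is an equivalence by Lemma~\ref{lemstab}(a)
and~\eqref{eqsigma}. On the fibers it is the product of the maps
\[
 \Def(Z/X_i\times N)\to\Def(C_0/A),\qquad \Map(M,N)\to\Def(C_1/A).
\]
Let $\nu$ be the normal bundle of $Z$ in $X_i\times N$. The tangent
maps are the pull-backs
\begin{align*}
 \RG(Z,\nu)&\to\RG\bigl(C_0,\ \nu\oplus\OO_{E_0}(E_0)\bigr),\\
 \RG(M,q^*T_N)&\to\RG\bigl(C_1,\ q^*T_N\oplus\OO_{E_1}(E_1)\bigr).
\end{align*}
They are quasi-isomorphisms by the K\"unneth formula
and~\eqref{eqsigma}. Hence $\beta$ is an equivalence.

The map $\alpha$ covers
\[
 \Def(X_i)\times\Def(D|_{U'})\longrightarrow\Def(X_i)\times\Def(q).
\]
This is an equivalence by the inductive hypothesis and
Lemma~\ref{lemstab}(b). By~\eqref{eqkan}, the map of fibers is the
composite
\[
 \lim_{j>i}\Map(X_i,X_j)\to\lim_{j>i}\Map(Z,Y_j)=\Map(Z,N)
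 \to\Def(Z/X_i\times N).
\]
The bundle $\iota_j^*T_{Y_j}$ contains $T_{X_j}\oplus T_{B_j}$, and
the quotient is the normal bundle of $\iota_j$. By~\eqref{eqsigma}
and (ii), neither $T_{B_j}$ nor this normal bundle has cohomology on
$Z$. Therefore $\RG(X_i,T_{X_j})\to\RG(Z,T_{Y_j})$ is a
quasi-isomorphism for each $j>i$. By~\eqref{eqmap}, the first arrow
is an equivalence.

The tangent map of the second arrow is induced by the surjection in
the exact sequence
\[
 0\to T_{B_{>i}}\to m^*T_N\to\nu\to0
\]
on $Z$. It is a quasi-isomorphism by~\eqref{eqsigma}. So $\alpha$ is
an equivalence too, and the induction is complete.
\end{proof}

\section{Discussion}\label{secdiscuss}

Universality theorems for moduli spaces begin with Mn\"ev's theorem
on configurations of points and lines~\cite{Mn}. Kapovich and
Millson~\cite{KM} transferred it to representation varieties.
Vakil~\cite{Va} transferred it to Hilbert schemes, to deformation
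spaces of smooth varieties and to many other moduli spaces. In these
arguments a system of equations is broken into additions and
multiplications, and each operation is modeled by a configuration.

For a homological vector field one must also record the identities
expressing $Q^2=0$, the identities between those, and so on. A
redundant incidence does not change the classical moduli scheme, but
it does change the derived one. In our proof all these identities are
contained in the homomorphisms between the lattices. The reason is
that a lattice has the same cohomology as its unipotent group in
every degree. This is also the step that requires rational
coefficients.

Our varieties have large dimension and are rational. Thus
Theorem~\ref{thmmain} does not contain Vakil's results on surfaces of
general type or on mixed characteristic. Nor does it contain the
examples of~\cite{BP}, which exist already for surfaces. No bound on
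the dimension is possible in the derived statement, since
$H^i(X,T_X)=0$ for $i>\dim X$. It would be interesting to know
whether one is possible in Corollary~\ref{corkur}.

Several tools used above have a long history. The schemes $X_\s$ are
a form of Quillen's passage from differential to simplicial
commutative algebras~\cite{Qu}. Deformations of diagrams were studied
by Illusie~\cite{Il}. Lemma~\ref{lemstab} is a derived version of the
classical stability theorems for fibrations and blow-ups, see
Horikawa~\cite{Ho}, and blowing up in order to record a configuration
is also a step in~\cite{Va}. The construction in
Section~\ref{secdiag} imitates the Reedy fibrant replacement of
homotopy theory. The surface $\Sigma$ plays the part of an interval,
and $Y_i$ plays the part of a mapping path space. Rigidity of actions
generated by translations and a dilation, as in Example~\ref{exbs},
is a known theme in smooth dynamics, see~\cite{As}. A realization
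theorem of a different kind is due to Orlov~\cite{Or}, who embeds
categories with a full exceptional collection into derived categories
of towers of projective bundles.

Two restrictions remain in Theorem~\ref{thmclass}. The first is
$H^0(X,T_X)=0$. To remove it one would have to realize quotient
stacks $[S/G]$, and our lattices destroy all continuous symmetries of
the diagram. The second is $H^{>0}(X,\OO_X)=0$. In general $\KS(X)$
is a homotopy Lie--Rinehart algebra over $\RG(X,\OO_X)$, and Hodge
theory imposes conditions on this pair. We do not know which pairs
occur.

\end{document}
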